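\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\FF{\mathcal F}
\def\II{\mathcal I}
\def\MM{\mathcal M}
\def\OO{\mathcal O}
\def\SS{\mathcal S}
\def\TT{\mathcal T}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{A Macaulay theorem for stable sheaves on projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to finitely many constants, the Chern characters of stable sheaves of any fixed rank and degree on a projective space of any dimension. They form a finite union of translates of Macaulay's sets of Hilbert polynomials of subschemes, suitably twisted. For large second Chern class a single translate suffices. In that range we obtain sharp bounds for all higher Chern characters, the optimal bound for Castelnuovo--Mumford regularity, and a description of the extremal sheaves. The main step is an infinitesimal argument which lifts very negative quotients from lines to linear subspaces.
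\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The first question about a moduli space of stable sheaves is whether it is empty. In rank one on $\P^n$ the answer is Macaulay's description of the Hilbert polynomials of subschemes \cite{Mac27,Har66}. On $\P^2$ it is the theorem of Dr\'ezet and Le Potier \cite{DLP85}. On $\P^3$ the published answers proceed one rank at a time and reach rank four \cite{OS85,MR87,Sch18,Sch21}. We show that, in every rank and dimension, the answer is governed by Macaulay's theorem.

We record Chern characters in the ring $K = K_0(\P^n) = \Z[h]/(h^{n+1})$. Here $h$ is the class of the structure sheaf of a hyperplane, and $z = 1-h$ is the class of $\OO(-1)$. We order $K$ by comparing Hilbert polynomials at large arguments. Let $\MM_p \subset K$ be the set of classes $[\OO_Z]$ of subschemes $Z \subset \P^n$ of codimension at least $p$, including the empty one. In Gotzmann's form, Macaulay's theorem says that $\MM_p$ consists of the sums
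\begin{equation}\label{eq:gotzmann}
m = h^{p_1} + z h^{p_2} + \dots + z^{g-1} h^{p_g}, \qquad p \leq p_1 \leq \dots \leq p_g \leq n .
\end{equation}
The number of terms is the \emph{Gotzmann number} $g(m)$.

\begin{thm}\label{thm:main}
Fix $n \geq 3$, $r \geq 1$ and $c \in \Z$. Among the torsion-free sheaves on $\P^n$ of rank $r$ and degree $c-1$ whose non-zero subsheaves all have slope less than $c/r$, there is a largest class $w = w(n,r,c)$. There is an integer $N = N(n,r,c)$ such that the following are equivalent for every $v \in K$ of rank $r$ and degree $c$ with $c_2(v) \geq N$.
\begin{enumerate}
\item There is a Gieseker-semistable sheaf of class $v$.
\item There is a slope-stable sheaf of class $v$.
\item The class $m = w + h - v$ lies in $\MM_2$.
\end{enumerate}
If these hold, then every Gieseker-semistable sheaf of class $v$ is $g(m)$-regular, and some slope-stable sheaf of class $v$ is not $(g(m)-1)$-regular.
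\end{thm}

Nothing is assumed about $c_3, \dots, c_n$. Condition (iii) is a chain of sharp inequalities, which bounds each $\ch_i$ with $i \geq 3$ by a polynomial in the preceding ones. Without any hypothesis on $c_2$ we prove the following.

\begin{thm}\label{thm:finite}
Fix $n \geq 3$, $r \geq 1$ and $c \in \Z$. There are finitely many triples $(v_i, k_i, p_i)$, with $v_i \in K$, $k_i \in \Z$ and $2 \leq p_i \leq n$, such that the set of classes of slope-stable sheaves of rank $r$ and degree $c$ on $\P^n$ is
\[
\bigcup_i \left( v_i - z^{k_i} \MM_{p_i} \right).
\]
\end{thm}

In particular, for fixed rank and degree, the existence of a stable sheaf is decided by finitely many polynomial inequalities in its class. In the following cases we compute $w$. We write $M(v)$ for the Gieseker moduli space.

\begin{cor}\label{cor:explicit}
Let $n \geq 3$.
\begin{enumerate}
\item We have $w(n,r,1) = r$ for all $r$, and $w(n,2,0) = 3z - z^2$.
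\item For $k \gg 0$, the largest class of a stable sheaf with rank $r$, $c_1 = 1$ and $c_2 = k+1$ is $r + z^k h$. The space $M(r + z^k h)$ is a $\Gr\bigl(r, \binom{k+n}{n-1}\bigr)$-bundle over the dual projective space.
\end{enumerate}
\end{cor}

For example, a class on $\P^4$ of rank $r$ with $c_1 = 1$ and $c_2 = d \gg 0$ is represented by a stable sheaf if and only if
\[
e := \frac{d^3 - (d-1)^3}{6} - \ch_3 \geq 0 \qquad \text{and} \qquad \ch_4 \leq \frac{e^2}{2} + de - \frac{d^4 - (d-1)^4}{24}.
\]

Up to twisting, Corollary \ref{cor:explicit}(i) covers all sheaves of rank two. For $n = 3$, $r = 2$ and large $c_2$, we recover the bounds on $\ch_3$ of Hartshorne \cite{Har80,Har88} and Okonek--Spindler \cite{OS85}. Schmidt \cite{Sch18} reproved these by wall-crossing and completed the description of the extremal moduli spaces. His paper is our starting point. Rank three on $\P^3$ is due to Mir\'o-Roig \cite{MR87} and rank four to Schmidt \cite{Sch21}. See \cite{AJO26} for recent work in rank two just below the bound. For arbitrary $n$ and $r$, the existence of some bounds goes back to Maruyama \cite{Mar81}. The theorems of Macaulay and Gotzmann have been extended to quotients of a fixed free module \cite{Hul95,Gas97,Del16}, but those results do not take stability into account. We know of no earlier classification of the above kind for $n \geq 4$.

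Our results leave finite data undetermined. We do not compute $N$ or the triples in Theorem \ref{thm:finite}, and we do not know $w$ in general. Finding $\ch_2(w)$ is already a problem of Dr\'ezet--Le Potier type on $\P^n$.

\subsection{Ingredients}

We fix $\ch_0, \dots, \ch_{j-1}$, let $\ch_j$ tend to $-\infty$, and restrict a stable sheaf $E$ to a general $\P^j$. The restriction need not be stable, and we only use its regularity.

If the regularity is small, we degenerate $E$ to a subsheaf of the cone over its restriction. All inequalities then hold with room to spare. If it is large, the restriction has a very negative quotient on a line. By differentiating this quotient as $\P^j$ moves, we show that these lines sweep out a linear space $\Lambda$ of codimension $j-1$. We then modify $E$ along $\Lambda$.

For $j = 2$ and $n = 3$, this modification is Hartshorne's reduction step along an unstable plane \cite{Har80}, which reappears as a wall in \cite{Sch18,Sch21}. The differentiation is in the spirit of the Grauert--M\"ulich theorem and of the lifting theorems of Laudal and Strano \cite{Lau78,Str88}.

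\subsection*{Notation}

We work over $\C$.

\begin{center}
\begin{tabular}{ r l }
$S$ & the homogeneous coordinate ring of $\P^n$ \\
$[E]$ & the class of a sheaf $E$ in $K$ \\
$x_i$ & the coefficient of $h^i$ in $x \in K$, so that $x_0$ is the rank and $x_1$ the degree \\
$\mu_{\max}(E)$ & the largest slope of a non-zero subsheaf of $E$ \\
$\Gamma_*(E)$ & $\bigoplus_{t \in \Z} H^0(E(t))$
\end{tabular}
\end{center}
The order on $K$ is the lexicographic order on $(x_0, \dots, x_n)$. We have $c_2(x) = \binom{x_1+1}{2} - x_2$. Restriction to a linear $\P^j$ is reduction modulo $h^{j+1}$.

\section{Preliminaries}

\subsection{Stability and regularity}

The \emph{splitting type} of a torsion-free sheaf is that of its restriction to a general line.

\begin{thm}[{Grauert--M\"ulich, \cite[Theorem 3.1.2]{HL10}}]\label{thm:GM}
Consecutive degrees in the splitting type of a slope-semistable torsion-free sheaf on projective space differ by at most one.
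\end{thm}

Applying this to Harder--Narasimhan factors, we see that torsion-free sheaves of fixed rank and degree with $\mu_{\max}$ bounded above have only finitely many splitting types.

\begin{lem}\label{lem:mumford}
\begin{enumerate}
\item Let $V$ be a coherent sheaf on projective space, and let $H$ be a hyperplane containing no associated point of $V$. Assume that $V|_H$ is $B$-regular, and let $t \geq B$. Then $H^i(V(t)) = 0$ for $i \geq 2$. The cokernel of $H^0(V(t)) \to H^0(V|_H(t))$ has dimension $h^1(V(t-1)) - h^1(V(t))$. If it is zero, then $H^1(V(t')) = 0$ for all $t' \geq t-1$.
\item A subsheaf of finite colength $R$ in a $B$-regular sheaf is $(B+R)$-regular.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is Mumford's argument in \cite[Lecture 14]{Mum66}. Part (ii) reduces to $R = 1$. That case follows because the $B$-th twist of a $B$-regular sheaf is globally generated.
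\end{proof}

\subsection{Macaulay classes}

\begin{thm}[{\cite{Mac27,Har66,Got78}}]\label{thm:gotzmann}
For $p \geq 1$, the set $\MM_p$ consists of the classes \eqref{eq:gotzmann}, and this expression is unique. If $[\OO_Z] = m$, then $\II_Z$ is $g(m)$-regular. The ideal sheaf of the lexicographic subscheme of class $m$ is not $(g(m)-1)$-regular.
\end{thm}

As a statement about Hilbert polynomials, this does not depend on the ambient space. Hence it also applies to subschemes of a linear space of codimension less than $p$. We have $\MM_{n+1} = \{0\}$.

Let $e_i$ be the number of terms in \eqref{eq:gotzmann} with exponent $p_l = i$. The order on $\MM_p$ is the lexicographic order on $(e_p, \dots, e_n)$, so $\MM_p$ is well ordered. Its elements are the classes
\begin{equation}\label{eq:step}
m = \sum_{0 \leq l < e} z^l h^p + z^e m', \qquad e \geq 0, \quad m' \in \MM_{p+1},
\end{equation}
and $g(m) = e + g(m')$. We will often use the identity
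\begin{equation}\label{eq:telescope}
z^a h^p - z^b h^p = \sum_{a \leq l < b} z^l h^{p+1} \qquad (a \leq b).
\end{equation}

\begin{lem}\label{lem:classes}
Let $1 \leq p \leq n$.
\begin{enumerate}
\item Let $m_1, \dots, m_q \in \MM_p$ and $a_1, \dots, a_q \leq b$. Then $\sum z^{a_i} m_i = z^b m$ with $m \in \MM_p$, and $b + g(m) \geq a_i + g(m_i)$ for all $i$.
\item If $x \geq 0$ is divisible by $h^p$, then $x \in z^b \MM_p$ for $b \gg 0$.
\item For every $C$ there is $e_0$ with the following property. If $x$ is divisible by $h^p$, $e = x_p \geq e_0$, and $|x_{p+i}| \leq C e^{1+i/2}$ for all $i \geq 1$, then $x \in \MM_p$.
\end{enumerate}
\end{lem}

\begin{proof}
All parts are clear for $p = n$. We use descending induction on $p$.

(i) Write $m_i$ as in \eqref{eq:step} with data $(e_i, m_i')$, and put $e = \sum e_i$. Match the $e$ terms $z^{a_i + l} h^p$, $0 \leq l < e_i$, with the terms $z^{b+l} h^p$, $0 \leq l < e$, so that no exponent of $z$ decreases. By \eqref{eq:telescope},
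\[
\sum_i z^{a_i} m_i - \sum_{0 \leq l < e} z^{b+l} h^p
\]
is the sum of the classes $z^{a_i + e_i} m_i'$ and of classes $z^a h^{p+1}$ with $a \leq b + e$. By induction it equals $z^{b+e} m'$, where $m' \in \MM_{p+1}$ and $b + e + g(m') \geq a_i + e_i + g(m_i')$. Now use \eqref{eq:step}.

(ii) If $x_p = 0$, use induction. If $x_p = e > 0$, then $x - e z^a h^p$ is divisible by $h^{p+1}$, with coefficient $x_{p+1} + ea$. This is positive for $a \gg 0$. Conclude by induction and (i).

(iii) Put $x' = z^{-e} \bigl( x - \sum_{0 \leq l < e} z^l h^p \bigr)$. The coefficient of $h^{p+i}$ in the sum is $(-1)^i \binom{e}{i+1}$, and the coefficient of $h^i$ in $z^{-e}$ is $O(e^i)$. Thus $x'$ is divisible by $h^{p+1}$, and
\[
e' := x'_{p+1} = \tfrac{1}{2} e^2 + O(e^{3/2}), \qquad x'_{p+1+i} = O(e^{2+i}) = O\bigl((e')^{1+i/2}\bigr).
\]
By induction $x' \in \MM_{p+1}$ for $e \gg 0$, and \eqref{eq:step} applies.
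\end{proof}

\subsection{Some first bounds}

Let $E$ be torsion-free, and let $\Pi \subset \P^n$ be a general linear space of dimension $j$, where $1 \leq j < n$. Choose coordinates $S = \C[X_0, \dots, X_j, Y_1, \dots, Y_{n-j}]$ with $\Pi = \{Y = 0\}$. The sheaf $V = E|_{\Pi}$ is torsion-free. The \emph{cone} $\widehat{V}$ is the sheaf on $\P^n$ associated with $\Gamma_*(V) \otimes \C[Y]$. Its class is the numerator of the Hilbert series of this module, that is, the Laurent polynomial
\begin{equation}\label{eq:cone}
[\widehat{V}] = (1-z)^{j+1} \sum_{t} h^0(V(t)) z^t .
\end{equation}

\begin{lem}\label{lem:cone}
If $V$ is $\rho$-regular, then $[E] = [\widehat{V}] - z^{\rho} m$ with $m \in \MM_{j+1}$, and $E$ is $(\rho + g(m))$-regular.
\end{lem}

\begin{proof}
Fix an embedding $E \subset P = \OO(a)^{\oplus r}$. Since $\Pi$ is general, $P/E$ is Tor-independent of $\OO_{\Pi}$. Hence $V \subset P|_{\Pi}$, and $E \cap \II_{\Pi}^q P = \II_{\Pi}^q E$ for all $q$.

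Let $\Gamma' \subset S(a)^{\oplus r}$ be spanned by the parts of lowest degree in $Y$ of the elements of $\Gamma_*(E)$. The previous equality shows that $\Gamma'$ is a submodule of $M = \Gamma_*(V) \otimes \C[Y]$. Its sheaf $E'$ is a flat Gr\"obner degeneration of $E$. So $[E'] = [E]$, and by semicontinuity it suffices to bound the regularity of $E'$.

The module $M$ is $\rho$-regular. Thus there is a surjection $\bigoplus S(-d_i) \to M$ with $d_i \leq \rho$ and with $(\rho+1)$-regular kernel $\Omega_0$. Let $\Omega$ be the preimage of $\Gamma'$. Intersecting with partial direct sums gives a filtration of the sheaf of $\Omega$ with quotients $\II_{Z_i}(-d_i)$, and
\[
[\widehat{V}] - [E] = \sum z^{d_i} [\OO_{Z_i}].
\]
The left side restricts to zero on $\Pi$, so every $Z_i$ has codimension at least $j+1$. By Lemma \ref{lem:classes}(i), the right side equals $z^{\rho} m$ with $m \in \MM_{j+1}$. By the same lemma and Theorem \ref{thm:gotzmann}, every $\II_{Z_i}(-d_i)$ is $(\rho + g(m))$-regular. The same then holds for the sheaves of $\Omega$ and of $\Gamma' = \Omega/\Omega_0$.
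\end{proof}

\begin{lem}\label{lem:max}
Let $2 \leq j \leq n$. Let $\TT$ be a non-empty set of torsion-free sheaves with finitely many splitting types and with the same class modulo $h^j$. Then their classes have a maximum $w$. Moreover, there is an integer $A$ such that every $F \in \TT$ satisfies $[F] = w - z^A m$ with $m \in \MM_j$, and is $(A + g(m))$-regular.
\end{lem}

\begin{proof}
Consider the sheaves in $\TT$ with one given splitting type. Lemma \ref{lem:cone}, applied to a line, gives $u \in K$ and $\rho \in \Z$ such that $[F] = u - z^{\rho} m_F$ with $m_F \in \MM_2$, and $F$ is $(\rho + g(m_F))$-regular. Since $\MM_2$ is well ordered, the $m_F$ have a minimum $m_{\min}$. There are finitely many splitting types, so $w$ exists.

Let $l = g(m_{\min})$. Write $m_F = m' + z^l m''$, where $m'$ consists of the first $l$ terms of \eqref{eq:gotzmann}, or of all terms if there are fewer. Then $m'' \in \MM_2$ and $g(m_F) \leq l + g(m'')$. There are finitely many possibilities for $m'$, and $m_F \geq m_{\min}$ implies $m' \geq m_{\min}$. Therefore the first summand in
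\[
w - [F] = (w - u + z^{\rho} m') + z^{\rho + l} m''
\]
is one of finitely many non-negative classes divisible by $h^2$. By Lemma \ref{lem:classes}(i) and (ii), there is $A$, independent of $F$, such that $w - [F] = z^A m$ with $m \in \MM_2$ and $A + g(m) \geq \rho + l + g(m'')$. Finally, $m$ is divisible by $h^j$, so it lies in $\MM_j$.
\end{proof}

\section{Classifying Chern characters of stable sheaves}

Fix $2 \leq j \leq n-1$ and a class $\bar{v} \in K/(h^j)$ of rank $r \geq 1$ and degree $c$. Let $\SS$ be the set of slope-stable sheaves whose class reduces to $\bar{v}$, and assume that $\SS \neq \emptyset$. For $j \geq 3$ put $\SS^+ = \SS$. For $j = 2$ let $\SS^+$ be the set of Gieseker-semistable sheaves of rank $r$ and degree $c$.

Let $\FF$ be the set of kernels of surjections $E \to G$, where $E \in \SS$ and $G$ is a torsion-free sheaf of rank one on a linear space of codimension $j-1$. This set is non-empty. Its members have fixed rank and degree and satisfy $\mu_{\max} \leq c/r$. By Lemma \ref{lem:max} their classes have a maximum $w$. We put
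\[
v(k) = w + z^k h^{j-1}.
\]

\begin{thm}\label{thm:level}
There is an integer $k_0$ such that the following hold for all $k \geq k_0$.
\begin{enumerate}
\item Let $E \in \SS^+$ with $[E] \equiv v(k)$ modulo $h^{j+1}$. Then $[E] = v(k) - z^k m$ with $m \in \MM_{j+1}$, and $E$ is $(k + g(m))$-regular.
\item If $m = 0$ in \textup{(i)}, then there is an exact sequence
\[
0 \to F \to E \to \OO_{\Lambda}(-k) \to 0,
\]
where $[F] = w$ and $\Lambda$ is a linear space of codimension $j-1$.
\item For every $m \in \MM_{j+1}$ there is $E \in \SS$ of class $v(k) - z^k m$ which is not $(k + g(m) - 1)$-regular.
\end{enumerate}
\end{thm}

\subsection{Restriction to a general linear space}

Let $E \in \SS^+$ and put $s = -[E]_j$. The integer $k$ with $[E] \equiv v(k)$ modulo $h^{j+1}$ is $k = s + w_j$. Throughout, $s$ is assumed to be large. All implied constants, including the meaning of ``large'', depend only on $n$, $j$ and $\bar{v}$.

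Let $\Pi$ be a general linear space of dimension $j$, and let $H \subset \Pi$ be a general hyperplane. Put
\[
V = E|_{\Pi}, \qquad W = E|_H, \qquad d(t) = h^1(V(t)), \qquad a = \lceil 2s/3 \rceil .
\]
The sheaf $W$ has class $\bar{v}$ and one of finitely many splitting types. Hence it is $B$-regular for a constant $B \geq 0$. This is clear if $j = 2$. If $j \geq 3$, it follows from Lemma \ref{lem:cone} applied to a line in $H$.

It follows that $h^0(V(t)) = O(1)$ for each fixed $t$, and that $h^0(V(t)) = 0$ for $t$ below a constant. Moreover $\chi(V(t)) + s$ is a polynomial determined by $\bar{v}$. Lemma \ref{lem:mumford} now shows that
\begin{equation}\label{eq:decrease}
d(B) = s + O(1), \quad \text{and for } t \geq B \text{ the function } d(t) \text{ decreases strictly until it is zero.}
\end{equation}
We distinguish two cases, according to whether $d(a)$ vanishes for general $\Pi$.

\begin{lem}\label{lem:small}
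If $d(a) = 0$, then the conclusion of Theorem \ref{thm:level}\textup{(i)} holds for $E$, with $m \neq 0$.
\end{lem}

\begin{proof}
For $t \geq B$ we have $h^0(V(t)) = \chi(V(t)) + d(t)$. By \eqref{eq:cone},
\[
[\widehat{V}] = u - s z^B h^j + h^{j+1} \sum_{B \leq t < a} d(t) z^t,
\]
where $u$ belongs to a finite set. The class $x = v(k) - [\widehat{V}]$ is divisible by $h^{j+1}$. By \eqref{eq:decrease} we have $d(t) \leq s - t + O(1)$ in the range of summation. Since $k = s + O(1)$,
\[
x_{j+1} = \frac{s^2}{2} - \sum_{B \leq t < a} d(t) + O(s) \geq \frac{s^2}{2} - \frac{4s^2}{9} + O(s) = \frac{s^2}{18} + O(s).
\]
Also $x_{j+1+i} = O(s^{2+i})$ for all $i \geq 0$. The class $z^{-k} x$ satisfies the same estimates, so it lies in $\MM_{j+1}$ by Lemma \ref{lem:classes}(iii).

The sheaf $V$ is $(a+1)$-regular. By Lemma \ref{lem:cone} we get $v(k) - [E] = x + z^{a+1} m'$ with $m' \in \MM_{j+1}$, and $E$ is $(a + 1 + g(m'))$-regular. Since $a + 1 \leq k$ and $x > 0$, Lemma \ref{lem:classes}(i) finishes the proof.
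\end{proof}

\begin{lem}\label{lem:line}
If $d(a) \neq 0$, then there is a line $L \subset \Pi$ with $\Hom(V, \OO_L(-a)) \neq 0$.
\end{lem}

\begin{proof}
Since $2(a - B) > d(B)$, \eqref{eq:decrease} gives an integer $t$ with $B < t \leq a$ and $d(t-1) - d(t) = 1$. Let $U_i \subset H^0(W(i))$ be the image of $H^0(V(i))$. Then $U_t$ has codimension one. The subspace $U_{t+1}$ is proper, because $d(t) \neq 0$.

Choose a non-zero functional $\lambda$ on $H^0(W(t+1))$ which vanishes on $U_{t+1}$. For a linear form $\ell$ on $H$, the functional $\lambda \circ \ell$ vanishes on $U_t$. These functionals are not all zero, since $W$ is $t$-regular. Hence the forms $\ell$ with $\lambda \circ \ell = 0$ are exactly those vanishing at some point $p \in H$.

The Koszul complex of these forms, tensored with $W$, is exact away from $p$. Since $H^i(W(t-i)) = 0$ for $i > 0$, their products with $H^0(W(t))$ span $H^0(\II_p W(t+1))$. So $\lambda$ is induced by a surjection $W \to \OO_p$. Its kernel $W'$ is $(B+1)$-regular, and $U_t = H^0(W'(t))$. In particular, $U_t$ generates $W'(t)$.

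Let $V_0(t) \subset V(t)$ be the subsheaf generated by global sections. It does not depend on $H$, and we have shown that $(V/V_0)|_H \cong \OO_p$ for general $H$. Thus $V/V_0$ has dimension one and multiplicity one. Modulo its zero-dimensional torsion it is $\OO_L(-b)$, for a line $L$ and an integer $b$.

Let $V'$ be the kernel of $V \to \OO_L(-b)$. Then $V'|_H = W'$, and $H^0(V'(t)) = H^0(V(t))$ surjects onto $H^0(W'(t))$. Lemma \ref{lem:mumford}(i) gives $H^1(V'(a)) = 0$. Hence the non-zero space $H^1(V(a))$ injects into $H^1(\OO_L(a-b))$, and $b \geq a + 2$.
\end{proof}

The next lemma shows that there is no room for two such quotients.

\begin{lem}\label{lem:room}
Let $T$ be a one-dimensional quotient of $V$ of multiplicity $R = O(1)$. Then $\chi(T) \geq -s - O(1)$.
\end{lem}

\begin{proof}
Let $V'$ be the kernel and put $t = B + R$. For general $H$, the subsheaf $V'|_H \subset W$ has colength $R$. By Lemma \ref{lem:mumford}, $H^i(V'(t)) = 0$ for $i \geq 2$. Hence $\chi(V'(t)) \leq h^0(V(t)) = O(1)$. On the other hand, $\chi(V(t)) = -s + O(1)$ and $\chi(T(t)) = \chi(T) + O(1)$.
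\end{proof}

\subsection{Lifting the line}

\begin{lem}\label{lem:lift}
If $d(a) \neq 0$, then there is a linear space $\Lambda \subset \P^n$ of codimension $j-1$ such that $\Hom(E, \OO_L(-a)) \neq 0$ for $L = \Lambda \cap \Pi$ and general $\Pi$.
\end{lem}

\begin{proof}
Put $\Gamma = \Gamma_*(E)$ and $D = \C[\xi_0, \xi_1]$. Use the chart of the Grassmannian in which $\Pi$ has the equations
\[
\eta_{\alpha} = Y_{\alpha} - \sum_{\beta = 0}^{j} \tau_{\alpha\beta} X_{\beta}, \qquad 1 \leq \alpha \leq n-j .
\]
A parametrized line $L \subset \Pi$ is a graded surjection $\gamma \colon S \to D$ with $\gamma(\eta_{\alpha}) = 0$ for all $\alpha$. A non-zero morphism $E \to \OO_L(-a)$ is a non-zero graded map $\varphi \colon \Gamma \to D(-a)$ with $\varphi(f e) = \gamma(f) \varphi(e)$ for $f \in S$ and $e \in \Gamma$.

Since $\Gamma$ is finitely presented, the triples $(\tau, \gamma, \varphi)$ form a scheme of finite type. By Lemma \ref{lem:line} it dominates the chart. We can therefore choose a family of such triples over an irreducible variety $Q$ which is \'etale over the chart. The derivatives $\partial/\partial\tau_{\alpha\beta}$ are defined on $Q$. At a general point of $Q$, put
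\[
\nu_{\alpha\beta} = \frac{\partial \gamma}{\partial \tau_{\alpha\beta}}, \qquad \varphi_{\alpha\beta} = \frac{\partial \varphi}{\partial \tau_{\alpha\beta}} .
\]
Each $\nu_{\alpha\beta} \colon S \to D$ is a derivation along $\gamma$. Differentiating the defining relations gives
\[
\nu_{\alpha\beta}(\eta_{\alpha'}) = \delta_{\alpha\alpha'} \gamma(X_{\beta}), \qquad
\varphi_{\alpha\beta}(f e) = \gamma(f) \varphi_{\alpha\beta}(e) + \nu_{\alpha\beta}(f) \varphi(e).
\]
Fix $\alpha$, $\beta$, $\beta'$, and set
\[
\nu = \gamma(X_{\beta'}) \nu_{\alpha\beta} - \gamma(X_{\beta}) \nu_{\alpha\beta'}, \qquad
\psi = \gamma(X_{\beta'}) \varphi_{\alpha\beta} - \gamma(X_{\beta}) \varphi_{\alpha\beta'} .
\]
Then $\nu$ vanishes on the ideal $I_{\Pi}$. We claim that it vanishes on $I_L$.

The rule
\[
f \cdot (p, q) = \bigl( \gamma(f) p, \; \gamma(f) q + \nu(f) p \bigr)
\]
makes $D(-a) \oplus D(1-a)$ a graded $S/I_{\Pi}$-module, and $(\varphi, \psi)$ is an $S$-linear map from $\Gamma$ to this module. Suppose that $\nu(f) \neq 0$ for some $f \in I_L$. Choose $e$ with $\varphi(e) \neq 0$. The image of $(\varphi, \psi)$ projects non-trivially to the first summand, and it contains $(0, \nu(f)\varphi(e)) \neq 0$. Its sheaf $T$ is therefore a quotient of $V$ of multiplicity two. It satisfies
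\[
\chi(T) \leq \chi(\OO_L(-a)) + \chi(\OO_L(1-a)) = 3 - 2a \leq 3 - \tfrac{4}{3} s .
\]
This contradicts Lemma \ref{lem:room}, and the claim follows.

Some $\gamma(X_{\beta})$ is non-zero. So the claim says that, for fixed $\alpha$, the restrictions of the $\nu_{\alpha\beta}$ to $I_L$ are proportional over the fraction field of $D$. In other words, the normal vector fields to $L$ induced by the $\partial/\partial\tau_{\alpha\beta}$ span a subsheaf of $N_{L/\P^n}$ of rank at most $n-j$. The evaluation map $Q \times \P^1 \to \P^n$ thus has generic differential of rank at most $n-j+1$. Since the characteristic is zero, the closure $\Lambda$ of its image is an irreducible variety of dimension at most $n-j+1$.

For general $\Pi$, the intersection $\Lambda \cap \Pi$ contains a line of our family. Hence $\dim \Lambda = n-j+1 \geq 2$. By Bertini's theorem $\Lambda \cap \Pi$ is an integral curve, so it is this line. Therefore $\Lambda$ has degree one.
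\end{proof}

\begin{lem}\label{lem:quotient}
If $d(a) \neq 0$, then there is a surjection $E \to \II_{Z/\Lambda}(-k')$, where $Z \subset \Lambda$ has codimension at least two in $\Lambda$ and $k' \geq a - O(1)$.
\end{lem}

\begin{proof}
Let $G_0$ be the quotient of $E|_{\Lambda}$ by its torsion as a sheaf on $\Lambda$. The space $H$ meets $\Lambda$ in a general point, and $W(B)$ is globally generated. So $R = \rk G_0 \leq h^0(W(B)) = O(1)$.

The line $L = \Lambda \cap \Pi$ is general in $\Lambda$. Hence a non-zero map $E \to \OO_L(-a)$ factors through $G_0|_L$. It follows that some Harder--Narasimhan factor of $G_0$ has a degree at most $-a$ in its splitting type. By Theorem \ref{thm:GM} its slope is at most $R - a$. The same bound holds for the slope of the last factor $G$, which is a quotient of $E$. Now $G|_L$ is a quotient of $V$ with
\[
\chi(G|_L) \leq \rk(G) (1 + R - a).
\]
Lemma \ref{lem:room} forces $\rk G = 1$, and so $G$ has the required form.
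\end{proof}

\subsection{Proofs of the theorems}

We first identify $\FF$ for $j = 2$.

\begin{lem}\label{lem:extension}
If $j = 2$, then $\FF$ is the set of torsion-free sheaves $F$ of rank $r$ and degree $c-1$ with $\mu_{\max}(F) < c/r$.
\end{lem}

\begin{proof}
Every member of $\FF$ has these properties. Conversely, let $F$ have them, and let $\Lambda$ be a hyperplane. Its equation gives an inclusion $F \subset F(1)$ with quotient $F|_{\Lambda}(1)$. Let $\sigma \colon \OO_{\Lambda}(-k) \to F|_{\Lambda}(1)$ be general, with $k \gg 0$, and let $E \subset F(1)$ be the preimage of its image. Then $E/F \cong \OO_{\Lambda}(-k)$. We show that $E$ is slope-stable.

Suppose that $E' \subset E$ is saturated, of rank $0 < r' < r$ and slope at least $c/r$. The subsheaf $F' = E' \cap F$ is saturated in $F$ and has slope less than $c/r$. Hence $E'/F'$ has rank one on $\Lambda$, and $c' = \deg F'$ satisfies $r'c/r - 1 \leq c' < r'c/r$. The determinant of $F'$ gives a section
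\[
\omega \in H^0\bigl( (\textstyle\bigwedge^{r'} F)^{\vee\vee}(-c') \bigr).
\]
Since $F'$ is saturated and $E' \subset F'(1)$, we have $\omega \neq 0$ and $\omega \wedge \sigma = 0$ at the generic point of $\Lambda$.

These sections $\omega$ lie in finitely many vector spaces which do not depend on $k$. Choose $b$ such that $F|_{\Lambda}(b)$ is globally generated. For any $\omega$ which is generically non-zero on $\Lambda$, there is a section $e$ of $F|_{\Lambda}(b)$ with $\omega \wedge e \neq 0$ generically. By considering multiples of $e$, we see that $\omega \wedge \sigma = 0$ imposes at least $h^0(\OO_{\Lambda}(k+1-b))$ linear conditions on $\sigma$. This number tends to infinity with $k$. So no such $\omega$ exists for general $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:level}]
We begin with (i) and (ii). By Lemma \ref{lem:small} we may assume $d(a) \neq 0$. Lemma \ref{lem:quotient} then gives
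\[
0 \to F \to E \to \II_{Z/\Lambda}(-k') \to 0 .
\]
For $j \geq 3$ put $\TT = \FF$. For $j = 2$ let $\TT$ be the set of torsion-free sheaves of rank $r$ and degree $c-1$ with $\mu_{\max} \leq c/r$ and class at most $w$. In both cases Lemma \ref{lem:max} applies to $\TT$, with maximum $w$.

We claim that $F \in \TT$. This is clear if $F \in \FF$. Otherwise $j = 2$, and by Lemma \ref{lem:extension} there is a saturated subsheaf $F' \subset F$ of slope $c/r$ and rank $0 < r' < r$. Gieseker semistability of $E$ gives $[F']_2 \leq -r's/r$. The quotient $F/F'$ has $\mu_{\max} \leq c/r$, and there are finitely many possibilities for its rank and degree. So $[F/F']_2$ is bounded above, by Lemma \ref{lem:max}. Hence $[F]_2 < w_2$ for large $s$, which proves the claim.

By Lemma \ref{lem:max} and \eqref{eq:step}, there is a constant $A$ such that
\[
[F] = w - \sum_{0 \leq l < b} z^{A+l} h^j - z^{A+b} m', \qquad b \geq 0, \quad m' \in \MM_{j+1},
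\]
and $F$ is $(A + b + g(m'))$-regular. Put $m'' = [\OO_Z] \in \MM_{j+1}$. The sheaf $\II_{Z/\Lambda}(-k')$ has class $z^{k'}(h^{j-1} - m'')$ and is $(k' + g(m''))$-regular. Comparing coefficients of $h^j$ gives $k = k' + b$. By \eqref{eq:telescope},
\[
v(k) - [E] = \sum_{0 \leq l < b} \bigl( z^{A+l} - z^{k'+l} \bigr) h^j + z^{A+b} m' + z^{k'} m'' .
\]
For large $s$ we have $k' > A$. By \eqref{eq:telescope} again, the first sum is a sum of $b(k' - A)$ classes $z^i h^{j+1}$ with $i < k$. Lemma \ref{lem:classes}(i) shows that $v(k) - [E] = z^k m$ with $m \in \MM_{j+1}$, and that
\[
k + g(m) \geq \max \{ A + b + g(m'), \; k' + g(m'') \}.
\]
So $E$ is an extension of two $(k + g(m))$-regular sheaves. This proves (i). All summands above are non-negative. If $m = 0$, they must vanish, so $b = 0$ and $m' = m'' = 0$. This proves (ii).

For (iii), choose $F \in \FF$ of class $w$. Let $E_0 \in \SS$ contain $F$, with $E_0/F$ torsion-free of rank one on a linear space $\Lambda$ of codimension $j-1$. Enlarge $k_0$ so that $F$ is $k_0$-regular and $\OO_{\Lambda}(-k_0)$ embeds in $E_0/F$. Let $Z \subset \Lambda$ be the lexicographic subscheme of class $m$. For $k \geq k_0$ embed $\II_{Z/\Lambda}(-k)$ in $E_0/F$, and let $E \subset E_0$ be its preimage.

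The sheaves $E$ and $E_0$ agree outside a set of codimension at least $j \geq 2$. So $E$ is slope-stable, and its class is $v(k) - z^k m$. If $E$ were $(k + g(m) - 1)$-regular, then so would be $E/F = \II_{Z/\Lambda}(-k)$. This contradicts Theorem \ref{thm:gotzmann}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Slope-stable bundles of every rank and degree exist on $\P^2$ \cite{DLP85}. Their cones restrict to them on a general plane, and hence are slope-stable. Thus Theorem \ref{thm:level} applies with $j = 2$. By Lemma \ref{lem:extension}, its class $w$ is the one in Theorem \ref{thm:main}.

Given $v$, put $k = w_2 - v_2$. This differs from $c_2(v)$ by a constant. By \eqref{eq:telescope},
\[
w + h - v = \sum_{0 \leq l < k} z^l h^2 + \bigl( v(k) - v \bigr).
\]
By \eqref{eq:step}, this class lies in $\MM_2$ if and only if $v(k) - v = z^k m'$ with $m' \in \MM_3$. In that case its Gotzmann number is $k + g(m')$. All statements now follow from parts (i) and (iii) of Theorem \ref{thm:level}.
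\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
For $2 \leq j \leq n$ and $\bar{v} \in K/(h^j)$, let $\Sigma(\bar{v})$ be the set of classes of slope-stable sheaves which reduce to $\bar{v}$. We show by descending induction on $j$ that $\Sigma(\bar{v})$ is a finite union of the required form. The case $j = 2$ is the theorem. We may assume $\Sigma(\bar{v}) \neq \emptyset$. By Lemma \ref{lem:max} it has a maximum $v_{\max}$.

If $j = n$, then $\Sigma(\bar{v}) = v_{\max} - \MM_n$, because subsheaves of finite colength in a slope-stable sheaf are slope-stable.

Let $j < n$. By Theorem \ref{thm:level}, the classes $v \in \Sigma(\bar{v})$ with $v_j \leq w_j - k_0$ form the set
\[
\bigcup_{k \geq k_0} \bigl( v(k) - z^k \MM_{j+1} \bigr) = v(k_0) - z^{k_0} \MM_j .
\]
The equality follows from \eqref{eq:step} and \eqref{eq:telescope}. The remaining classes satisfy $w_j - k_0 < v_j \leq (v_{\max})_j$. They form the union of finitely many sets $\Sigma(\bar{v}')$ with $\bar{v}' \in K/(h^{j+1})$, and the induction hypothesis applies.
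\end{proof}

\section{Geometric structure of the extremal moduli spaces}

It remains to prove Corollary \ref{cor:explicit}. Here $j = 2$ throughout.

\subsection{The class $w$ for $c = 1$}

In this case $\FF$ consists of the slope-semistable sheaves of rank $r$ and degree zero. It contains $\OO^{\oplus r}$. Let $F \in \FF$ satisfy $[F] \geq r$, and filter it with slope-stable torsion-free factors $F_i$ of degree zero. The Bogomolov inequality gives
\[
\ch_2(F_i) \leq \ch_2(F_i^{\vee\vee}) \leq 0 .
\]
Since $\ch_2(F) \geq 0$, equality holds throughout. A slope-stable reflexive sheaf with $\ch_1 = \ch_2 = 0$ is a flat vector bundle \cite{BS94}. So $F_i^{\vee\vee} \cong \OO$. Hence $[F_i] \leq 1$, with equality only if $F_i \cong \OO$. We conclude that $w = r$, and that $\OO^{\oplus r}$ is the only member of $\FF$ of this class.

\subsection{The class $w$ for $r = 2$, $c = 0$}

Now $\FF$ consists of the slope-stable sheaves of rank two and degree $-1$. On a projective space of dimension greater than the rank, slope semistability is preserved by restriction to a general hyperplane \cite{Mar80}. So the restriction $V$ of $F \in \FF$ to a general plane is stable.

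A stable sheaf on $\P^2$ of rank two and degree $-1$ has $c_2 \geq 1$, with equality only for $\Omega_{\P^2}(1)$ \cite{DLP85}. The cone over $\Omega_{\P^2}(1)$ lies in $\FF$ and has class $3z - z^2$. If $c_2(F) > 1$, then $[F]$ is smaller than this class. If $c_2(F) = 1$, then $[F] \leq 3z - z^2$ by Lemma \ref{lem:cone}. Hence $w = 3z - z^2$.

\subsection{The moduli space for $c = 1$}

Let $k \gg 0$ and $R = \binom{k+n}{n-1}$. Rank and degree are coprime, so all semistable sheaves are slope-stable. By Theorem \ref{thm:level}, the class $r + z^k h$ is the largest one with $c_2 = k+1$, and each stable sheaf of this class is an extension
\[
0 \to \OO^{\oplus r} \to E \to \OO_{\Lambda}(-k) \to 0
\]
for a hyperplane $\Lambda$. The extension class is a vector $\sigma$ of $r$ elements of the $R$-dimensional space
\[
\Ext^1(\OO_{\Lambda}(-k), \OO) = H^0(\OO_{\Lambda}(k+1)).
\]

If the entries of $\sigma$ are linearly dependent, then $\OO$ is a direct summand of $E$, so $E$ is not stable. If they are independent, then $E$ is stable. Indeed, in the proof of Lemma \ref{lem:extension} we have $c' = 0$, so $\omega$ is constant, and $\omega \wedge \sigma = 0$ would give a linear relation among the entries.

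The subsheaf $\OO^{\oplus r}$ is generated by $H^0(E)$. Thus $E$ determines $\Lambda$ and the span of the entries of $\sigma$, and is determined by them. Let $\mathbb{G}$ be the $\Gr(r,R)$-bundle over the dual projective space which parametrizes these pairs. The construction of Lemma \ref{lem:extension}, applied to the tautological subbundle, gives a flat family over $\mathbb{G}$. We obtain a bijective morphism $\mathbb{G} \to M(r + z^k h)$, and $\dim \mathbb{G} = n + rR - r^2$.

Put $T = \OO_{\Lambda}(-k)$. We have $\ext^1(T,T) = n$ and $\ext^1(T, \OO) = R$. The groups $\Hom(T, \OO)$, $\Hom(\OO, T)$, $\Ext^1(\OO, T)$ and $\Ext^1(\OO, \OO)$ vanish. So the spectral sequence which computes $\Ext^*(E,E)$ from the filtration $\OO^{\oplus r} \subset E$ starts with dimension $r^2 + 1$ in total degree zero, and dimension $n + rR$ in total degree one. Since $E$ is simple, the differentials leaving degree zero have total rank $r^2$. Therefore
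\[
\ext^1(E,E) \leq n + rR - r^2 = \dim \mathbb{G}.
\]
It follows that the moduli space is smooth. By Zariski's main theorem, the bijective morphism from $\mathbb{G}$ is an isomorphism. This completes the proof of Corollary \ref{cor:explicit}. \qed

\end{document}
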